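\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cut}{cut}

\title[Non-uniqueness of bounded Lam\'e parameters]{Non-uniqueness of bounded Lam\'e parameters and exact elastic shielding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the inverse boundary value problem of static isotropic elasticity with bounded measurable, uniformly strongly convex Lam\'e parameters. We prove that uniqueness fails in every dimension $n\geq2$. This includes the plane, where bounded measurable conductivities are known to be determined. We first show that finitely many displacements and tractions with a symmetric positive definite energy matrix are exact Cauchy data for a mixture of three isotropic materials. We then assemble such mixtures into a shell of finite contrast, inside which every solution is a rigid motion.
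\end{abstract}

\maketitle

\section{Introduction}

Smooth Lam\'e parameters are now known to be determined by static boundary measurements, both in two dimensions \cite{IY15} and in three \cite{OAI26b,DD26}. The measurements make sense for parameters that are only bounded and measurable, as in composite materials. For this class the uniqueness question has, to our knowledge, remained open in every dimension $n\geq 2$. In this article we answer it in the negative. Along the way we solve the problem of realizing finitely many prescribed measurements exactly.

\subsection{The inverse problem}

Let $\Omega\subset\R^n$, $n\geq2$, be a bounded Lipschitz domain. We call real functions $\lambda,\mu\in L^\infty(\Omega)$ \emph{strongly convex} if, for some $c>0$,
\[
\mu\geq c\quad\text{and}\quad n\lambda+2\mu\geq c\quad\text{a.e. in }\Omega.
\]
Write $e(u)=\frac12(\nabla u+\nabla u^t)$ and $\bC_{\lambda,\mu}e=\lambda(\operatorname{tr}e)I+2\mu e$. For $f\in (H^{1/2}(\p\Omega))^n$ the problem
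\begin{equation}\label{eq:lame}
\begin{cases}
\dv(\bC_{\lambda,\mu}e(u))=0&\text{in }\Omega,\\
u=f&\text{on }\p\Omega
\end{cases}
\end{equation}
has a unique solution $u\in(H^1(\Omega))^n$. The Dirichlet-to-Neumann (DN) map is given by
\[
\langle\Lambda_{\lambda,\mu}f,v|_{\p\Omega}\rangle=\int_\Omega\bC_{\lambda,\mu}e(u):e(v)\,dx,\qquad v\in(H^1(\Omega))^n.
\]
Throughout, $\lambda_0,\mu_0$ are arbitrary strongly convex constants and $\bC_0=\bC_{\lambda_0,\mu_0}$. We put
\[
D=(-1,1)^n,\qquad D^+=(-2,2)^n,\qquad S=D^+\setminus\overline D.
\]

\begin{theorem}[Non-identifiability of bounded Lam\'e parameters]\label{thm:main}
Let $n\geq2$. For every sufficiently large $M$ there is a measurable function $m:S\to\{M^{-1},1,M\}$ with the following properties.
\begin{itemize}
\item[(1)] \textbf{Exact shielding.} Let $\lambda,\mu\in L^\infty(D^+)$ be strongly convex, with $(\lambda,\mu)=(m\lambda_0,m\mu_0)$ in $S$. Then every $H^1$ solution of $\dv(\bC_{\lambda,\mu}e(u))=0$ in $D^+$ satisfies $e(u)=0$ in $D$.
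\item[(2)] \textbf{Non-uniqueness.} Let $\Omega$ be any bounded Lipschitz domain, translated and dilated so that $\overline{D^+}\subset\Omega$. Let $\lambda_j,\mu_j\in L^\infty(\Omega)$, $j=1,2$, be strongly convex. If the two pairs agree outside $D$ and equal $(m\lambda_0,m\mu_0)$ in $S$, then
\[
\Lambda_{\lambda_1,\mu_1}=\Lambda_{\lambda_2,\mu_2}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The parameters in $D$ are arbitrary. Hence uniqueness fails even if $\lambda$ is known, or $\mu$ is known, or the Poisson ratio is a known constant. The two media may take finitely many values and be homogeneous near $\p\Omega$. We make no claim about small contrast or continuous parameters, and we do not claim that the shell itself is undetectable.
\end{remark}

In three dimensions, Nakamura--Uhlmann \cite{NU94} and Eskin--Ralston \cite{ER02} proved uniqueness for smooth parameters with $\mu$ close to a constant. The smallness condition was removed in \cite{OAI26b,DD26}. For the conductivity equation in the plane, Astala and P\"aiv\"arinta \cite{AP06} proved uniqueness for all bounded measurable coefficients with a positive lower bound. Theorem \ref{thm:main} shows that their theorem has no counterpart in plane elasticity.

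The closest negative results also concern the conductivity equation. Bounded measurable counterexamples were given for $n=3$ in \cite{OAI26a}, and for all $n\geq3$, with some fractional Sobolev regularity, in \cite{CJLT26}. The argument of \cite{OAI26a} realizes two prescribed fields exactly in a block, repeats the block at all scales, and then applies the transformation $\gamma\mapsto\rho^2\gamma$. We also repeat blocks with finitely many prescribed fields. However, that transformation is not available for the Lam\'e system, so we shield an open set instead. The cloaks of \cite{GLU03} hide open sets too, but with degenerate anisotropic coefficients. In elasticity the underlying changes of variables do not even preserve the form of the equations \cite{MBW06}.

\subsection{Finitely many measurements}

A \emph{pair} on an open set $O$ consists of a vector field $u\in H^1(O)$ and a symmetric matrix field $\sigma\in L^2(O)$ with $\dv\sigma=0$. No relation between $u$ and $\sigma$ is assumed. A \emph{system} $U=(u_i,\sigma_i)_{i=1}^N$ is a list of pairs. Its \emph{energy matrix} is
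\[
G_O(U)_{ij}=\int_O e(u_i):\sigma_j\,dx .
\]
Cubes are open and parallel to the axes. For a cube $Q$ of side $\ell$ we set
\[
\|U\|_Q=\max_i\Big(\sup_Q|(\nabla u_i,\sigma_i)|+\ell^{1/2}\,[(\nabla u_i,\sigma_i)]_{C^{0,1/2}(Q)}\Big).
\]
We call $U$ \emph{$\kappa$-admissible} on $Q$ if $0<\|U\|_Q<\infty$, the matrix $G_Q(U)$ is symmetric, and
\[
G_Q(U)\geq\kappa\,|Q|\,\|U\|_Q^2\,I .
\]

\begin{theorem}[Exact realization of Cauchy data]\label{thm:finite}
Given $N\geq1$ and $0<\kappa\leq1$, there is $M_0=M_0(n,\bC_0,N,\kappa)$ with the following property. Let $M\geq M_0$, and let $(u_i,\sigma_i)_{i=1}^N$ be $\kappa$-admissible on a cube $Q$ with outer normal $\nu$. Then there are a measurable $m:Q\to\{M^{-1},1,M\}$ and $v_1,\dots,v_N\in (H^1(Q))^n$ such that
\[
\dv(m\bC_0e(v_i))=0\ \text{ in }Q,\qquad v_i=u_i,\quad m\bC_0e(v_i)\nu=\sigma_i\nu\ \text{ on }\p Q .
\]
\end{theorem}

The conclusion forces $G_Q(U)$ to be symmetric and nonnegative, so the condition on the energy matrix is close to necessary. Approximate and discrete forms of this flexibility are known: see Milton--Cherkaev \cite{MC95} for effective tensors, Camar-Eddine--Seppecher \cite{CS03} for limits of energies in three dimensions, and Guevara Vasquez--Milton--Onofrei \cite{GMO11} for spring networks, including planar ones. From \cite{CS03,GMO11} we borrow the idea of superposing trusses with responses of rank one. What is new in Theorem \ref{thm:finite} is exactness at a finite contrast that is uniform in the data.

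Parts of the method resemble the boundary determination argument of Caro, Lai, Lin and Zhou \cite[Section 2.2]{CLLZ19}. There, concentrated oscillating data dominate a boundary energy pairing. The divergence-free flux is written as a curl, so that it can be cut off, and the distance to a true solution is estimated by duality. We prescribe energies rather than measure them. Concentrated oscillating pairs, localized through a stress potential, move any desired energy matrix across the common face of two cubes (Lemma \ref{lem:transfer}). The medium is chosen after the fields, and the remainder is again estimated against a divergence-free field, here in the form due to Prager and Synge \cite{PS47}.

\subsection{Outline}

Section \ref{sec:local} contains the localization lemmas. In Section \ref{sec:approx} we realize Cauchy data approximately by thin trusses. Section \ref{sec:exact} removes the error by iteration and proves Theorem \ref{thm:finite}. The shell of Theorem \ref{thm:main} is constructed in Section \ref{sec:shield}.

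\section{Localization of displacements and stresses}\label{sec:local}

\subsection{Preliminaries}

We write $a\odot b=\frac12(a\otimes b+b\otimes a)$. Let $\cR$ be the space of rigid motions, that is, of affine fields $r$ with $e(r)=0$. The \emph{defect} of a pair is $\sigma-\bC_0e(u)$. Dilations act on pairs by $(u,\sigma)\mapsto(\ell^{-1}u(\ell\,\cdot),\sigma(\ell\,\cdot))$. Admissibility is invariant under dilations, translations and multiplication by nonzero scalars.

A pair on a cube $Q$ is \emph{null} if $u\in H_0^1(Q)$ and $\int_Q\sigma:e(v)\,dx=0$ for all $v\in H^1(Q)$. Compactly supported pairs are null. To \emph{modify} a system is to add null pairs to it. This changes neither its displacements and tractions on $\p Q$ nor the matrix $G_Q$.

We use two standard facts about a bounded connected Lipschitz domain $Y$.
\begin{itemize}
\item[(K)] A bounded functional $\Phi$ on $(H^1(Y))^n$ that vanishes on $\cR$ has the form $\Phi(v)=\int_Y\tau:e(v)\,dx$, with $\tau$ symmetric and $\|\tau\|_{L^2}\leq C_Y\|\Phi\|$.
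\item[(B)] There is a bounded linear operator $B$ from the fields $f\in (L^\infty(Y))^n$ orthogonal to $\cR$ to the symmetric fields in $W_0^{1,2n}(Y)\subset C^{0,1/2}(\R^n)$, with $\dv Bf=f$.
\end{itemize}
Fact (K) follows from Korn's inequality. For (B), recall that Bogovski\u\i's operator inverts the divergence on functions of mean zero, and maps $W_0^{k,p}(Y)$ to $W_0^{k+1,p}(Y)$ for $k\geq0$ and $1<p<\infty$ \cite[Section III.3]{Gal11}. Summing over repeated indices, solve $\p_jH_{ij}=f_i$. The skew part of $H$ has mean zero, so we can solve $\p_k\Theta_{ijk}=\frac12(H_{ij}-H_{ji})$ with $\Theta_{ijk}=-\Theta_{jik}$. Belinfante's symmetrization
\[
(Bf)_{ij}=H_{ij}-\p_k(\Theta_{ijk}-\Theta_{ikj}-\Theta_{jki})
\]
has the required properties.

Let $Q_1\Subset Q_2$ be concentric cubes. Take $\chi\in C_c^\infty(Q_2;[0,1])$ equal to one near $\overline{Q_1}$, and a cubical shell $Y\Subset Q_2\setminus\overline{Q_1}$ containing the support of $\nabla\chi$. For a pair on $Q_2$ and $r\in\cR$ we have $\int\sigma\nabla\chi\cdot r=\int\sigma:e(\chi r)=0$. Hence
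\begin{equation}\label{eq:cut}
\cut(u,\sigma)=\big(\chi u,\ \chi\sigma-B(\sigma\nabla\chi)\big)
\end{equation}
is a compactly supported pair that equals $(u,\sigma)$ near $\overline{Q_1}$. The $C^{0,1/2}$ norm of $B(\sigma\nabla\chi)$ is at most $C\|\sigma\|_{L^\infty(Y)}$.

\subsection{Stress potentials}

The constant in \eqref{eq:cut} depends on the shell. For uniform bounds we use a potential. In this subsection $x=(x',x_n)$, and the indices $a,b$ run from $1$ to $n-1$. For a symmetric field $\Psi=(\Psi_{ab})$ define a symmetric $n\times n$ field $\cP\Psi$ by
\[
(\cP\Psi)_{ab}=\p_n^2\Psi_{ab},\qquad(\cP\Psi)_{an}=-\p_n\p_b\Psi_{ab},\qquad(\cP\Psi)_{nn}=\p_a\p_b\Psi_{ab}.
\]
Then $\dv\cP\Psi=0$.

\begin{lemma}\label{lem:prep}
Let $L\geq3$ be an integer, $Q=(0,L)^n$ and $Q'=(1,L-1)^n$. Every system with $\|U\|_Q\leq1$ has a modification $V$ which is smooth near $\overline{Q'}$ and has zero defect on $\p Q'$. Moreover, $\|V\|_Q<\infty$, and $\|V\|_c\leq C(n,\bC_0)$ on every unit lattice cube $c\subset Q$.
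\end{lemma}

\begin{proof}
We treat each pair separately. Put $Q'_s=(1-s,L-1+s)^n$. All cutoffs below have derivatives bounded independently of $L$.

Let $\rho\in C_c^\infty(-\frac18,\frac18)$ be even with integral one. Then $\rho-\delta_0=k''$ for a Lipschitz function $k$ supported in the same interval. Let $*$ denote convolution in $x_n$, and put $\Psi_{ab}=k*\sigma_{ab}$. From $\dv\sigma=0$ we obtain
\[
\p_n\Psi_{ab}=k'*\sigma_{ab},\qquad\p_b\Psi_{ab}=-k'*\sigma_{an},\qquad\cP\Psi=\rho*\sigma-\sigma .
\]
Take $\zeta\in C_c^\infty(Q'_{3/4})$ equal to one on $Q'_{1/2}$, and add the pair $(\zeta(\rho*u-u),\cP(\zeta\Psi))$. The commutator $\cP(\zeta\Psi)-\zeta\cP\Psi$ involves only $\Psi$, $\p_n\Psi$ and $\p_b\Psi_{ab}$. Thus the added pair has bounded norm on every unit cube. Repeat this in each coordinate direction. On $Q'_{3/8}$ the result is the mollification of $(u,\sigma)$ in all variables, so every derivative of its defect is bounded there.

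Let $R$ be this defect, multiplied by a cutoff in $C_c^\infty(Q'_{1/4})$ equal to one on $\overline{Q'}$. Translate the hyperplane of a face of $Q'$ to $\{x_n=0\}$, and suppose that $R=x_n^qR_q(x')+O(|x_n|^{q+1})$ with $q\geq0$. By strong convexity, the map $\alpha\mapsto\bC_0(\alpha\odot e_n)e_n$ is invertible on $\R^n$. So we can write $R_q=\bC_0(\alpha\odot e_n)-T$ with $Te_n=0$. Let $\chi\in C_c^\infty(-\frac14,\frac14)$ equal one near zero. The pair
\begin{equation}\label{eq:taylor}
\Big(\chi(x_n)\frac{x_n^{q+1}}{q+1}\,\alpha(x'),\ \ \cP\Big(\chi(x_n)\frac{x_n^{q+2}}{(q+1)(q+2)}\,T(x')\Big)\Big)
\end{equation}
is supported in $Q'_{1/4}$ and has defect $-x_n^qR_q+O(|x_n|^{q+1})$. Add it to our pair, and add its defect to $R$. Now $R$ vanishes to order $q+1$ on this hyperplane. Its order of vanishing on a perpendicular coordinate hyperplane drops by at most two.

For $k=1,\dots,n$ in turn, make $R$ vanish to order $3^{n-k}$ on both face hyperplanes normal to $e_k$. Since $2\sum_{k'>k}3^{n-k'}=3^{n-k}-1$, at the end $R=0$ on $\p Q'$. The number of steps depends only on $n$, which gives the bound.
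\end{proof}

\begin{lemma}\label{lem:transfer}
Let $c,c'$ be disjoint cubes with sides in $\{1,2\}$, whose closures meet in a face $F$ of side one of one of them. There are smooth pairs $A_1,\dots,A_N$, $B_1,\dots,B_N$, supported within distance $1/10$ of the center of $F$ and with zero defect on $F$, such that the following holds. For a system $U=(U_i)_{i=1}^N$ with $\|U\|_c<\infty$, a number $\beta$ and an $N\times N$ matrix $X$, put
\[
V_i=U_i+\beta B_i+\sum_kX_{ik}A_k .
\]
Then
\begin{equation}\label{eq:transfer}
G_c(V)-G_c(U)=G_{c'}(U)-G_{c'}(V)=\beta\,\Xi'(U)+X\big(\beta I+\Xi(U)\big).
\end{equation}
Here $\Xi(U)$ and $\Xi'(U)$ are linear in $U$ and bounded by $C\max_i\sup_c|(\nabla u_i,\sigma_i)|$, and $\Xi(V)=\beta I+\Xi(U)$.

In particular, if $\|U\|_c\leq C_1$, we can fix $\beta=\beta(C_1)$ so that $|(\beta I+\Xi(U))^{-1}|\leq1$. Then \eqref{eq:transfer} takes any prescribed value $J$, with $|X|\leq |J|+C(C_1)$.
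\end{lemma}

\begin{proof}
Assume that $F\subset\{x_n=0\}$ and that $e_n$ points out of $c$. Take smooth functions $\psi_k(x')$, with disjoint supports close to the center of $F$, such that the $\phi_k=\p_1^2\psi_k$ have norm one in $L^2(F)$. With a narrow cutoff $\chi(x_n)$, start from the pairs
\[
(\chi\phi_ke_n,\ 0)\qquad\text{and}\qquad\big(0,\ \cP(\chi\psi_k\,e_1\otimes e_1)\big).
\]
Remove their defects on $F$ by adding \eqref{eq:taylor} with $q=0$, which has zero displacement and traction on $F$. Call the results $A_k$ and $B_k$. Their Cauchy data on $F$ are $(\phi_ke_n,0)$ and $(0,\phi_ke_n)$.

By Green's formula, the change in $G_c$ is the change in $\int_Fu_i\cdot\sigma_je_n$. The sum $G_c+G_{c'}$ is unchanged. This gives \eqref{eq:transfer} with
\[
\Xi_{kj}=\int_F\phi_k\,e_n\cdot\sigma_je_n,\qquad\Xi'_{ij}=\int_F\phi_j\,e_n\cdot u_i .
\]
The bound on $\Xi'$ holds because $\phi_j$ has mean zero.
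\end{proof}

\section{Approximate realization of Cauchy data}\label{sec:approx}

\subsection{Trusses of rank one}

Let $P$ be a cube, and let $\Gamma_a$ be finitely many disjoint, nonempty, relatively open subsets of its open faces. A \emph{truss} is a finite graph with straight edges, called bars. Its nodes are \emph{free nodes} in $P$ and \emph{terminals} in $\bigcup_a\Gamma_a$. Each terminal belongs to just one bar, whose other end is free.

A bar $b$ has ends $b^\pm$, length $|b|$ and direction $t_b=(b^+-b^-)/|b|$. A family of tensions $(s_b)$ is an \emph{equilibrium} if there are forces $F_p\in\R^n$ at the terminals such that
\begin{equation}\label{eq:equil}
\sum_bs_b\,t_b\cdot\big(v(b^+)-v(b^-)\big)=\sum_{p\text{ terminal}}F_p\cdot v(p)
\end{equation}
for all nodal displacements $v$. Trusses are in \emph{general position} if distinct trusses have no common node, no two bars overlap in a segment, no node is interior to a bar, and no point is interior to three bars.

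\begin{lemma}\label{lem:truss}
For $1\leq j\leq N$, let $\omega_a^j\in\cR^*$ satisfy $\sum_a\omega^j_a=0$. There are $N$ trusses in general position such that the equilibria of the $j$th truss form a one-dimensional space, spanned by an equilibrium with
\[
\sum_{p\in\Gamma_a}F_p\cdot r(p)=\omega_a^j(r)\qquad\text{for all $a$ and all }r\in\cR .
\]
\end{lemma}

\begin{proof}
For each $j$ choose affinely independent hubs $z_0,\dots,z_n\in P$, and join $z_0$ to the other hubs. For each $a$ and $k$, join $z_k$ to $n$ affinely independent points of $\Gamma_a$. We obtain general position for all $N$ trusses by choosing the hubs, and then the terminals, one at a time. Indeed, each hub need only avoid finitely many lines, and each terminal finitely many points.

Fix $j$. Give tension one to the bars between hubs. They contribute $\sum_kH_k\cdot v(z_k)$ to the left side of \eqref{eq:equil}, and this functional vanishes on $\cR$. Choose vectors $F_{a,k}$ with $\omega_a^j(r)=\sum_kF_{a,k}\cdot r(z_k)$. For one index $a$, add $H_k-\sum_{a'}F_{a',k}$ to $F_{a,k}$. This does not change $\omega_a^j$, and afterwards $\sum_aF_{a,k}=H_k$. The directions of the $n$ bars from $z_k$ to $\Gamma_a$ form a basis, so we can choose their tensions with $\sum s_bt_b=F_{a,k}$. We have found an equilibrium with the required forces. Delete the bars of zero tension.

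It remains to make the equilibrium unique up to a factor. We do this inside a small ball around each hub. Put the hub at the origin. Its bars, numbered $1,\dots,q$ with $q\geq2$, lie on distinct rays. They exert nonzero radial forces $f_1,\dots,f_q$ with sum zero. Choose a large generic vector $g_0$ such that each
\[
g_i=g_0+f_1+\dots+f_i
\]
satisfies $g_i\cdot g_0>0$ and is parallel to none of $f_1,\dots,f_q$. Note that $g_q=g_0$. Define rays $\gamma_i=\R_+g_i$ for $0<i<q$, and $\gamma_0=\gamma_q=-\R_+g_0$.

For $i=1,\dots,q$, choose a nondegenerate triangle $\Delta_i$ with one nonzero vertex on each of $\gamma_{i-1}$, the $i$th bar, and $\gamma_i$. These lie on three distinct coplanar lines, so no side of $\Delta_i$ is radial or meets the origin. Take $\Delta_{i+1}$ in a ball around the origin that misses the sides of $\Delta_i$. Remove the hub, and let the $i$th bar end at its vertex of $\Delta_i$. Add the sides of the triangles as bars. Finally, join $\Delta_i$ to $\Delta_{i+1}$ along $\gamma_i$, where $\Delta_{q+1}=\Delta_1$.

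The forces $g_{i-1},f_i,-g_i$ at the vertices of $\Delta_i$ lie in its plane and have zero resultant and moment. They are therefore balanced by tensions in its sides, and our equilibrium extends to the new truss. Each free node now has three coplanar, pairwise nonparallel bars. The tension in any one of them determines the other two. The graph of free nodes is connected, so the space of equilibria has dimension one.

General position is preserved. Two radial bars can share a ray only if they lie along $\gamma_i$ and $\gamma_{i'}$ with $0<i<i'-1<q-1$. In that case their ranges of distances to the origin are disjoint. Every new node is the end of a radial bar, and sides of different triangles do not meet. So every new crossing involves exactly one radial bar and one side.
\end{proof}

\subsection{Approximate solutions and the energy estimate}

\begin{proposition}\label{prop:approx}
Let $P\Subset P^+$ be concentric cubes and let $A\subset P^+\setminus\overline P$ be compact. Let $U$ be a smooth system near $\overline{P^+}$, with zero defect in $P^+\setminus P$ and with $G_P(U)$ symmetric positive definite. Let $\eps>0$. For all sufficiently large $M$, there are $m:P^+\to\{M^{-1},1,M\}$, equal to one near $A$, and solutions $\hat v_i\in H^1(P^+)$ of $\dv(m\bC_0e(\hat v_i))=0$ with
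\[
\|\hat v_i-u_i\|_{C^2(A)}\leq\eps .
\]
\end{proposition}

\begin{proof}
After taking linear combinations of the pairs, we may assume $G_P(U)=I$.

\emph{Step 1: pads.} Divide the faces of $P$ into $(n-1)$-dimensional cubes $a$, with small side $\rho$ and centers $x_a$. Let $Y_a$ be the cube of side $\rho$ that stands on $a$ outside $P$. Let $Z_a\subset Y_a$ be the cube of side $\rho/4$ with a face $\Gamma_a\subset a$ centered at $x_a$. We call $Z_a$ a pad. Put
\[
\Phi_a^j(v)=\int_a\sigma_j\nu\cdot v,\qquad\omega_a^j=\Phi^j_a|_{\cR}.
\]
Then $\sum_a\Phi_a^j(v)=\int_P\sigma_j:e(v)$, and so $\sum_a\omega_a^j=0$.

Using cutoffs, change $u_i$ inside the cubes $Y_a$ so that it equals the constant $u_i(x_a)$ on $Z_a$, with gradient bounded independently of $\rho$. We have $\sum_a\omega_a^j(u_i(x_a))=\delta_{ij}+O(\rho)$. Applying the inverse of this matrix gives Lipschitz fields $v_i$ on $P^+\setminus P$, constant on each pad, with
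\begin{equation}\label{eq:pads}
\sum_a\omega_a^j(v_i|_{Z_a})=\delta_{ij},\qquad\|v_i-u_i\|^2_{H^1(P^+\setminus\overline P)}\leq C\rho .
\end{equation}

\emph{Step 2: displacements.} Take the trusses and tensions of Lemma \ref{lem:truss}. With $b$ ranging over the $j$th truss, set
\[
k_j=\sum_bs_b^2\,|b|\;t_b\cdot\bC_0^{-1}(t_b\otimes t_b)t_b>0,\qquad E_{ib}=\delta_{ij}\,k_j^{-1}s_b\,\bC_0^{-1}(t_b\otimes t_b).
\]
We look for values of $v_i$ at the free nodes such that
\[
t_b\cdot\big(v_i(b^+)-v_i(b^-)\big)=|b|\;t_b\cdot E_{ib}t_b\quad\text{for every bar }b.
\]
The cokernel of this linear system is the space of equilibria. So the $j$th truss imposes one solvability condition, namely $\sum_pF_p\cdot v_i(p)=\delta_{ij}$. This holds by \eqref{eq:pads}.

Extend $t_b\cdot v_i$ affinely along each bar. At a crossing this prescribes two independent components of $v_i$, and we choose any vector with those components. (It is this freedom that makes the argument work in the plane.) Nodes and crossings divide the bars into segments, on which we interpolate $v_i$ linearly.

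On a segment of $b$, the vector $\p_{t_b}v_i-E_{ib}t_b$ is orthogonal to $t_b$. It therefore equals $Wt_b$ for some skew matrix $W$. Extend $v_i$ affinely, with gradient $E_{ib}+W$, to a thin double cone with tips at the ends of the segment. If these cones are thin enough, they meet each other and $\p P$ only at their tips, and at positive angles. Hence $v_i$ is Lipschitz on the union of the cones and $P^+\setminus P$. Extend it to a Lipschitz field on $P^+$. Nothing so far depends on $M$.

\emph{Step 3: the medium and the stresses.} Thicken each bar of the $j$th truss to a circular cylinder of cross-sectional measure $k_j/M$. Its radius $h_j$ is comparable to $h=M^{-1/(n-1)}$. At a terminal, prolong the cylinder by $O(h)$ so that its end disc lies in the pad. Around each free node of the $j$th truss place a ball of radius $2h_j$. Set $m=M$ on the cylinders, balls and pads. Set $m=M^{-1}$ on the rest of $P$, and $m=1$ elsewhere. Constants in estimates involving $h$ may depend on $\rho$.

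We represent the functional $\sum_a\Phi_a^j$ by a new stress. Let $\Pi_a$ be the projection onto $\cR$ in $L^2(Z_a)$. By (K) and scaling, $v\mapsto\Phi_a^j(v-\Pi_av)$ is represented by a stress in $Y_a$ with squared $L^2$ norm at most $C\rho^n$. These squared norms have sum at most $C\rho$.

It remains to represent $\sum_a\omega_a^j(\Pi_av)$. Put the stress $Mk_j^{-1}s_b\,t_b\otimes t_b$ in the cylinder of each bar $b$ of the $j$th truss. Its pairing with $e(v)$ is the left side of \eqref{eq:equil}, with point values replaced by averages over the end discs. We group these terms by nodes and pads.
\begin{itemize}
\item The terms at a free node form a functional that vanishes on $\cR$. By (K) and scaling, it is canceled by a stress in the ball, of squared norm $O(h^{2-n})$.
\item The terms in the pad $Z_a$ agree with $\omega^j_a$ on $\cR$, because $t_b\cdot r$ is constant along the line of $b$ for $r\in\cR$. The normalized measure on an end disc has squared $H^{-1}(\R^n)$ norm $O(h^{2-n}|\log h|)$. By (K), a stress in $Z_a$ with squared norm of this order turns these terms into $\omega_a^j(\Pi_av)$.
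\end{itemize}
Let $\tau_j$ be the sum of all these stresses and of $\sigma_j1_{P^+\setminus P}$. It has the same pairing with every $e(v)$ as $\sigma_j$ does, so $\dv\tau_j=0$ in $P^+$.

\emph{Step 4: the remainder.} Consider
\[
\mathrm{Err}_i=\int_{P^+}m^{-1}|\tau_i-m\bC_0e(v_i)|^2\,dx .
\]
In the cylinders the integrand vanishes, except within $O(h)$ of the nodes and crossings. Those neighborhoods contribute $O(Mh^n+M^{-1}h^{2-n}|\log h|)=O(h|\log h|)$. The pads, where $e(v_i)=0$, also contribute $O(h|\log h|)$. The set $\{m=M^{-1}\}$, where $\tau_i=0$, contributes $O(M^{-1})$. The set $\{m=1\}$ contributes at most $C\rho$, by \eqref{eq:pads} and the vanishing of the defect. Thus $\mathrm{Err}_i\leq C\rho$ for all $M\geq M(\rho)$, with $C$ independent of $\rho$.

Let $\hat v_i$ be the solution in $P^+$ with the boundary values of $v_i$, and put $d_i=\hat v_i-v_i\in H^1_0(P^+)$. Since $\tau_i$ is divergence free,
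\[
\int_{P^+}m\bC_0e(d_i):e(d_i)\,dx=\int_{P^+}\big(\tau_i-m\bC_0e(v_i)\big):e(d_i)\,dx .
\]
Hence $\int m|e(d_i)|^2\leq C\rho$. We have $m\geq1$ outside $P$. Korn's inequality on the fixed shell $P^+\setminus\overline P$, together with \eqref{eq:pads}, gives $\|\hat v_i-u_i\|_{H^1(P^+\setminus\overline P)}\leq C\rho^{1/2}$. For small $\rho$, this difference solves the constant coefficient Lam\'e system in a fixed neighborhood of $A$. Interior regularity completes the proof.
\end{proof}

\section{Exact realization of Cauchy data}\label{sec:exact}

\subsection{One step of the iteration}

We solve the equation exactly in most of the cube. What remains is a layer of small cubes, whose admissibility constant does not depend on the original one.

\begin{lemma}\label{lem:step}
There is $\kappa_0=\kappa_0(n,\bC_0,N)\in(0,1]$ with the following property. For each $0<\kappa\leq1$ there is $M_1$ such that, if $M\geq M_1$, every $\kappa$-admissible system $U$ of $N$ pairs on a cube $Q$ has a modification $V=(v_i,\tau_i)$ satisfying:
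\begin{itemize}
\item[(a)] on a concentric cube $Q'$ we have $\tau_i=m\bC_0e(v_i)$ for all $i$, with $m:Q'\to\{M^{-1},1,M\}$;
\item[(b)] $Q\setminus Q'$ is tiled by finitely many cubes, on each of which $V$ is $\kappa_0$-admissible;
\item[(c)] $|Q\setminus Q'|\leq\frac12|Q|$ and $\operatorname{tr}G_{Q\setminus Q'}(V)\leq\frac12\operatorname{tr}G_Q(U)$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix an integer $L\geq8n/\kappa$. By scaling we may take $Q=(0,L)^n$, and we put $Q'=(1,L-1)^n$. Call the unit lattice cubes in $Q\setminus Q'$ \emph{outer cubes}. There are at most $2nL^{n-1}\leq\kappa L^n/4$ of them. After normalization, it suffices to treat the systems in
\[
\mathcal F=\{U:\ \|U\|_Q\leq1,\ u_i(0)=0,\ G_Q(U)\text{ symmetric},\ G_Q(U)\geq\kappa L^nI\}.
\]
This set is compact for uniform convergence of $(\nabla u_i,\sigma_i)$. So we only need to find $M_1$ for a neighborhood in $\mathcal F$ of a fixed $U^0\in\mathcal F$. Below, $K_0$ denotes constants that depend only on $n,\bC_0,N$.

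\emph{Step 1: supplying energy to the outer cubes.} Apply Lemma \ref{lem:prep} to $U^0$. Then apply Lemma \ref{lem:transfer} at every face $F$ that separates an outer cube from another lattice cube in $Q$, with a fixed large $\beta\leq K_0$ and a matrix $X_F$. The added pairs for different faces have disjoint supports. We obtain modifications $U^X$ of $U^0$, where $X=(X_F)$. They are smooth near $\overline{Q'}$ and have zero defect on $\p Q'$.

The map $X\mapsto(G_c(U^X))_{c\text{ outer}}$ is affine. It is onto, because each outer cube is joined to a lattice cube in $Q'$ by a path crossing at most $n$ faces. Each face lies on a bounded number of these paths. Hence there is $X^0$ with
\[
G_c(U^{X^0})=I,\qquad\|U^{X^0}\|_c\leq K_0\qquad\text{for all outer }c.
\]

\emph{Step 2: removing the defect near $\p Q'$.} Let $\chi_\eta$ be a smooth cutoff that equals one within distance $\eta$ of $\p Q'$ and vanishes beyond distance $2\eta$, with $|\nabla\chi_\eta|\leq C/\eta$. Let $R$ be the defect of a pair in $U^X$. Since $R=0$ on $\p Q'$, we have $\|\chi_\eta R\|_{C^{0,1/2}}=O(\eta^{1/2})$. In a fixed ball containing $\overline Q$, solve
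\[
\dv(\bC_0e(z)-\chi_\eta R)=0
\]
with zero boundary values. Schauder estimates give $\|z\|_{C^{1,1/2}}=O(\eta^{1/2})$. Add $\cut(z,\bC_0e(z)-\chi_\eta R)$ to the pair, using \eqref{eq:cut} for $Q'\Subset Q$. Near $\overline{Q'}$ the new pair is smooth and has defect $(1-\chi_\eta)R$.

This operation is linear in the pair. The energy matrices of the outer cubes are now quadratic polynomials in $X$. As $\eta\to0$, their coefficients converge to those of the surjective affine map of Step 1. By the implicit function theorem, for small $\eta$ there is $X$ close to $X^0$ for which all these matrices equal $I$. Fix such $\eta$ and $X$, and call the resulting system $V^1$.

Then $\|V^1\|_c\leq K_0$ on the outer cubes, and $\Xi(V^1)$ is invertible at each face used in Step 1. The matrix
\[
G_{Q'}(V^1)=G_Q(U^0)-\sum_{c\text{ outer}}I
\]
is symmetric positive definite.

\emph{Step 3: filling $Q'$.} Choose concentric cubes $P\Subset Q'\Subset P^+$ close to $Q'$. Then $V^1$ is smooth near $\overline{P^+}$ and has zero defect in $P^+\setminus P$. It follows that $G_P(V^1)$ is symmetric. It is positive definite if $P$ is close enough to $Q'$.

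Fix the operator \eqref{eq:cut} for $Q'\Subset P^+$. Apply Proposition \ref{prop:approx} to $V^1$, with a closed cubical shell $A$ that contains the part outside $Q'$ of the supports occurring in \eqref{eq:cut}. Put
\[
V^2_i=V^1_i+\cut\big((\hat v_i,m\bC_0e(\hat v_i))-V^1_i\big).
\]
This is a modification of $U^0$ that satisfies (a). On the outer cubes it is as close to $V^1$ in norm as we wish, for all sufficiently large $M$.

\emph{Step 4: nearby systems and symmetry.} For $U\in\mathcal F$ close to $U^0$, use \eqref{eq:cut} for $Q'\Subset Q$ and put
\[
V^3=V^2+(U-U^0)-\cut(U-U^0).
\]
This is a modification of $U$, and it equals $V^2$ on $Q'$. On the outer cubes, as $U\to U^0$, the gradients and stresses of $V^3-V^2$ tend to zero uniformly, and $\|V^3-V^2\|_c\leq C(n)+o(1)$. Note that $V^3-V^2$ does not depend on $M$. Thus, for $M$ large and $U$ in a fixed neighborhood of $U^0$, each $G_c(V^3)$ is as close to $I$ as we wish, and each $\Xi(V^3)$ is close to $\Xi(V^1)$.

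Since $n\geq2$, the outer cubes are connected through their common faces. Apply \eqref{eq:transfer} on a spanning tree of such faces, with $\beta=0$ and small matrices $X$, so that all outer cubes have the same energy matrix. Call the result $V$. It is unchanged on $Q'$. The common matrix is a multiple of $G_Q(U)-G_{Q'}(V)$, which is symmetric by (a). We now have
\[
\tfrac12I\leq G_c(V)\leq2I,\qquad\|V\|_c\leq K_0
\]
on every outer cube, with $K_0\geq1$ independent of $\kappa$ and $L$. This gives (b) with $\kappa_0=1/(2K_0^2)$. The bound on the number of outer cubes gives (c).
\end{proof}

\subsection{Proof of Theorem \ref{thm:finite}}

Let $M_0$ be the larger of the constants $M_1$ for $\kappa$ and for $\kappa_0$. Apply Lemma \ref{lem:step} to $Q$, then to each remaining cube, and so on. After $k$ rounds we have a modification $(v_i^k,\tau_i^k)$ of $U$ and a finite union $O_k$ of cubes on which it is $\kappa_0$-admissible. Outside $O_k$ we have $\tau_i^k=m\bC_0e(v_i^k)$, and nothing there is changed later. By (b) and (c),
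\[
|O_k|\leq2^{-k}|Q|,\qquad\sum_i\int_{O_k}\big(|e(v_i^k)|^2+|\tau_i^k|^2\big)\,dx\leq C2^{-k}\operatorname{tr}G_Q(U).
\]
The total energy matrix is conserved, and its part on $O_k$ is positive. Therefore
\[
\sum_i\int_{Q\setminus O_k}\big(|e(v_i^k)|^2+|\tau_i^k|^2\big)\,dx\leq CM\operatorname{tr}G_Q(U).
\]
So $m$ is defined almost everywhere, and $e(v_i^k)$ and $\tau_i^k$ converge in $L^2(Q)$. By Korn's inequality, $v_i^k-u_i$ converges in $H_0^1(Q)$. The limit $(v_i,\tau_i)$ is a modification of $U$ with $\tau_i=m\bC_0e(v_i)$ almost everywhere. \qed

\section{Construction of the shielding shell}\label{sec:shield}

Put $K=\p D$. We will find a medium in $S$ in which any displacement of $K$ extends to a solution that is rigid and traction free on $\p D^+$. There are infinitely many such displacements. We arrange that only boundedly many independent fields occur in each cube of a Whitney decomposition. Until the end of Lemma \ref{lem:energy}, constants depend only on $n$.

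\subsection{Extension of displacements and stresses}

For $j\geq1$, tile the layer
\[
\{1+2^{-j}<|x|_\infty<1+2^{1-j}\}
\]
by dyadic cubes of side $2^{-j}$. In this section $Q$ always denotes one of these cubes. Two cubes are \emph{adjacent} if their closures meet in an $(n-1)$-dimensional face $F$. This defines a graph of bounded degree. Let $d$ be its distance.

We also use a tree of \emph{cells} $a\subset K$. The only cell of level one is $K$ itself. The cells of level $j\geq2$ are the dyadic $(n-1)$-dimensional cubes of side $2^{-j}$ in the faces of $K$. For a cell $a$ of level $j$, write $\ell_a=2^{-j}$, and let $\hat a$ be its parent. Let $Q_a$ be the cube of layer $j$ directly above $a$, and let $Q_K$ be any cube of the first layer. Assign to each cube $Q$ a nearest cell $a(Q)$ of the same level, so that $a(Q_a)=a$.

Write $a\sim b$ if $a\neq b$ and the two cells are assigned to cubes whose closures meet. The distances $d(Q,Q_{a(Q)})$ and $d(Q_a,Q_{\hat a})$ are bounded, and so is $d(Q_a,Q_b)$ for $a\sim b$.

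A rigid motion that vanishes on a hyperplane is zero. By scaling, for each fixed $C_1$,
\begin{equation}\label{eq:rigid}
\sup_{\operatorname{dist}(x,a)\leq C_1\ell_a}\big(|r(x)|^2+\ell_a^2|\nabla r|^2\big)\leq C\ell_a^{1-n}\int_a|r|^2,\qquad r\in\cR .
\end{equation}

Let $f\in C^\infty(\R^n;\R^n)$. Everything below depends linearly on $f$. Let $r_a=r_a(f)$ be the projection of $f$ onto $\cR$ in $L^2(a)$. Take a Whitney partition of unity $\chi_Q$ on $\overline S\setminus K$, with $\chi_Q$ supported in $\frac98Q$. Then $\chi_Q=1$ on $\frac12Q$. Set
\[
w_f=\sum_Q\chi_Q\,r_{a(Q)} .
\]
Extensions of this kind are standard; compare \cite{DM04}. By \eqref{eq:rigid}, $w_f$ is Lipschitz. It equals $f$ on $K$ and $r_K$ on $\p D^+$.

Next we construct stresses that transmit forces and moments between cubes. For $\omega\in\cR^*$, let $L_Q\omega$ be the field of the form $1_{\frac12Q}\,r'$, with $r'\in\cR$, such that $\int L_Q\omega\cdot r=\omega(r)$ for all $r\in\cR$. Let $b\sim a$ or $b=\hat a$, and fix a shortest path from $Q_a$ to $Q_b$. Apply (B) on the union of each two consecutive cubes and their common face. Up to similarity there are finitely many such domains. We obtain a symmetric field $\tau[a,b;\omega]\in C^{0,1/2}(\R^n)$, supported in the closed cubes of the path, with
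\begin{equation}\label{eq:tau}
\int\tau[a,b;\omega]:e(v)\,dx=\int(L_{Q_a}\omega-L_{Q_b}\omega)\cdot v\,dx,\qquad|Q|\,\big\|(0,\tau[a,b;\omega])\big\|_Q^2\leq C\ell_a|\omega|_a^2 .
\end{equation}
Here $|\cdot|_a$ is the norm on $\cR^*$ dual to that of $L^2(a)$.

For $a\sim b$ define $\omega_{ab}=-\omega_{ba}\in\cR^*$ by
\[
\omega_{ab}(r)=\langle r_a-r_b,r\rangle_{ab},\qquad\langle r,r'\rangle_{ab}=\ell_a^{-1}\int_ar\cdot r'+\ell_b^{-1}\int_br\cdot r' .
\]
Define $s_a,t_a\in\cR$ and $\theta_a\in\cR^*$ by
\[
\int_as_a\cdot r=\sum_{b\sim a}\omega_{ab}(r),\qquad t_a=t_{\hat a}+s_a,\qquad\theta_a(r)=\int_at_{\hat a}\cdot r,
\]
with the convention $t_{\hat K}=0$. Put
\begin{equation}\label{eq:sigma}
\sigma_f=\sum_{\{a,b\}:\,a\sim b}\tau[a,b;\omega_{ab}]+\sum_{a\neq K}\tau[a,\hat a;\theta_a].
\end{equation}
The sum is locally finite in $\R^n\setminus\overline D$. The total load that it places on $Q_a$ is
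\[
\sum_{b\sim a}\omega_{ab}(r)+\theta_a(r)-\sum_{b:\,\hat b=a}\theta_b(r)=\int_a(s_a+t_{\hat a}-t_a)\cdot r=0 .
\]
Hence $\dv\sigma_f=0$ in $\R^n\setminus\overline D$. Also $\sigma_f=0$ outside $D^+$.

\subsection{Redistribution of the energy}

Put $G_Q(f,g)=\int_Qe(w_f):\sigma_g\,dx$. These bilinear forms need not be symmetric or positive. The next lemma corrects this by exchanges between adjacent cubes. For a bilinear form $\cE$ we write $\cE(f)=\cE(f,f)$.

\begin{lemma}\label{lem:energy}
There are symmetric nonnegative forms $\cE_Q$ and $\cE_F$ of rank at most $N=N(n)$, and bilinear forms $J_{Q,F}$, with the following properties. For adjacent cubes $Q,Q'$ with common face $F$, we have $J_{Q,F}=-J_{Q',F}$ and
\begin{gather}
|J_{Q,F}(f,g)|^2\leq C\,\cE_F(f)\,\cE_F(g),\label{eq:J}\\
|Q|\,\|(w_f-r_{a(Q)},\sigma_f)\|_Q^2\leq C\,\cE_F(f)\leq C'\,\cE_Q(f).\label{eq:dom}
\end{gather}
Moreover,
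\begin{equation}\label{eq:balance}
G_Q+\sum_FJ_{Q,F}=\cE_Q,\qquad\sum_Q\cE_Q(f)<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Consider the quadratic forms
\[
I_a=\frac12\sum_{b\sim a}\langle r_a-r_b,r_a-r_b\rangle_{ab},\qquad H_a=\ell_a\int_a|t_{\hat a}|^2,\qquad T_a=\ell_a\int_a|t_a|^2,
\]
which we identify with their symmetric bilinear forms. By \eqref{eq:rigid}, $\ell_a\int_a|s_a|^2\leq CI_a$. Hence $T_a\leq\frac32H_a+CI_a$. For a small constant $\delta>0$ it follows that
\begin{equation}\label{eq:Ea}
E_a:=I_a+\delta(2H_a-T_a)\geq\tfrac12I_a+\tfrac\delta2H_a .
\end{equation}
The ranks of the forms $E_a$ are bounded. By \eqref{eq:rigid}, \eqref{eq:tau} and \eqref{eq:Ea}, there is $R_0$ such that
\begin{equation}\label{eq:local}
|Q|\,\|(w_f-r_{a(Q)},\sigma_f)\|_Q^2\leq C\sum_{d(Q_a,Q)\leq R_0}E_a(f).
\end{equation}

Start with the form $G_Q$ in each cube $Q$. We move forms along shortest paths in the graph, in three stages. Let $J_{Q,F}$ be the net form that enters $Q$ through $F$.

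First, split $G_Q$ according to the terms of \eqref{eq:sigma}. Since $w_f=r_a(f)$ on $\frac12Q_a$, formula \eqref{eq:tau} shows that the contributions of $\{a,b\}$ add up to
\[
\langle r_a(f)-r_b(f),\,r_a(g)-r_b(g)\rangle_{ab}.
\]
Move half of each of them to $Q_a$ and half to $Q_b$. The contributions of the terms $\tau[b,a;\theta_b]$, where $b$ runs over the children of $a$, add up to
\[
\sum_{b:\,\hat b=a}\int_bt_a(g)\cdot\big(r_b(f)-r_a(f)\big)=\int_at_a(g)\cdot f-\int_at_a(g)\cdot f=0 .
\]
Move them all to $Q_a$. Now each $Q_a$ holds $I_a$, and the other cubes hold zero.

Second, move $2\delta H_a$ from $Q_{\hat a}$ to $Q_a$, for every $a\neq K$. Since $\sum_{\hat b=a}2H_b=T_a$, the cube $Q_a$ now holds $E_a$.

All paths used so far have bounded length, and each face is crossed a bounded number of times. Fix a large integer $R>R_0$ and put
\[
\mathcal N_a=\{Q:\ d(Q,Q_a)\leq R\},\qquad\cE_F=\sum_{a:\ Q,Q'\in\mathcal N_a}E_a,\qquad\cE_Q=\sum_{a:\ Q\in\mathcal N_a}\frac{E_a}{\#\mathcal N_a},
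\]
where $Q,Q'$ are the two cubes that share $F$. By \eqref{eq:Ea} and \eqref{eq:local}, if $R=R(n)$ is large, then every form moved across $F$ so far obeys \eqref{eq:J}. The same estimates give \eqref{eq:dom}.

Third, distribute $E_a$ in equal parts over the cubes of $\mathcal N_a$. The paths stay in $\mathcal N_a$, so these forms obey \eqref{eq:J} by the Cauchy--Schwarz inequality. The cube $Q$ now holds $\cE_Q$, which is the identity in \eqref{eq:balance}. The ranks of $\cE_Q$ and $\cE_F$ are bounded.

Finally, fix $f$. On a cell $a$ of level $j$ we have $|r_a-r_b|\leq C_f2^{-j}$ for $b\sim a$. Hence $|s_a|\leq C_f$ and $|t_a|\leq C_fj$ on $a$. It follows that $E_a(f)\leq C_fj^22^{-jn}$. There are $O(2^{j(n-1)})$ cells of level $j$, so $\sum_Q\cE_Q(f)=\sum_aE_a(f)$ is finite.
\end{proof}

\begin{proposition}\label{prop:shell}
For all sufficiently large $M$ there is a measurable $m:S\to\{M^{-1},1,M\}$ with the following property. For each $f\in(H^{1/2}(K))^n$ there is $W\in (H^1(S))^n$ such that $W=f$ on $K$, $W=r_K(f)$ on $\p D^+$, and
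\begin{equation}\label{eq:W}
\int_Sm\bC_0e(W):e(v)\,dx=0\qquad\text{for all }v\in (H^1(S))^n\text{ with }v|_K=0 .
\end{equation}
\end{proposition}

\begin{proof}
We first consider smooth $f$. Let $F$ be the common face of $Q$ and $Q'$. Choose a basis $f_1,\dots,f_k$, $k\leq N$, modulo the null space of $\cE_F$, with $\cE_F(f_i,f_j)=|Q|\delta_{ij}$. By \eqref{eq:dom}, the corresponding system has bounded norm on $Q$ once rigid motions are subtracted. By \eqref{eq:J}, the matrix $|Q|^{-1}J_{Q,F}(f_i,f_j)$ is bounded. After scaling, Lemma \ref{lem:transfer} provides pairs of bounded norm whose addition moves the matrix $J_{Q,F}(f_i,f_j)$ from $Q'$ to $Q$.

Extend these additions linearly in $f$, by zero on the null space of $\cE_F$. For $f$ in that null space, $e(w_f)$ and $\sigma_f$ vanish on both cubes, and so do $J_{Q,F}(f,\cdot)$ and $J_{Q,F}(\cdot,f)$. Thus exactly the form $J_{Q,F}$ has been moved.

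Do this at all faces. The added pairs have disjoint supports. By \eqref{eq:dom} and \eqref{eq:balance}, the resulting pairs $(w'_f,\sigma'_f)$ satisfy
\[
\int_Qe(w_f'):\sigma_g'\,dx=\cE_Q(f,g),\qquad|Q|\,\|(w'_f-r_{a(Q)},\sigma'_f)\|_Q^2\leq C\,\cE_Q(f),
\]
with $C=C(n,\bC_0)$.

In each cube $Q$, choose an $\cE_Q$-orthonormal basis modulo the null space of $\cE_Q$. It gives a $\kappa$-admissible system of at most $N$ pairs, with $\kappa$ independent of $Q$. Apply Theorem \ref{thm:finite}, with the same $M$ in every cube. (If $\cE_Q=0$, take $m=1$ in $Q$.) This defines $m$ on $S$, independently of $f$. Extend the modifications linearly, by zero on the null space of $\cE_Q$. On that null space $e(w'_f)=\sigma_f'=0$ in $Q$.

For every smooth $f$ we thus obtain a field $W$ and a stress $\Sigma$ with
\[
\Sigma=m\bC_0e(W)\ \text{ in }S,\qquad\int_Q\Sigma:e(W)\,dx=\cE_Q(f).
\]
We have only added null pairs, in a locally finite way. So $\Sigma$, extended by zero, is divergence free in $\R^n\setminus\overline D$. The strains added at the faces and in the cubes are square summable, by \eqref{eq:balance}. By Korn's inequality, $W-w_f\in H^1_0(S)$. Hence $W$ has the stated traces. Identity \eqref{eq:W} holds for smooth $v$ that vanish near $K$, and then in general by density.

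For general $f$, take smooth $f_k\to f$ in $H^{1/2}(K)$. The fields $W_k$ solve the same elliptic system in $S$, and their Dirichlet data converge. They therefore converge in $H^1(S)$, and the limit has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $m$ be given by Proposition \ref{prop:shell}. Write $\bC=\bC_{\lambda,\mu}$, and let $u$ be a solution in $D^+$. Take $W$ and $r=r_K(f)$ for $f=u|_K$. Choosing $v=u-W$ in \eqref{eq:W} gives
\[
\int_S\bC e(W):e(u)\,dx=\int_S\bC e(W):e(W)\,dx .
\]
The field that equals $u-r$ in $D$ and $W-r$ in $S$ belongs to $H_0^1(D^+)$. Testing the equation for $u$ with it, we find
\[
0=\int_D\bC e(u):e(u)\,dx+\int_S\bC e(u):e(W)\,dx=\int_D\bC e(u):e(u)\,dx+\int_S\bC e(W):e(W)\,dx .
\]
Both terms on the right are nonnegative. Hence $e(u)=0$ in $D$, which proves (1).

For (2), let $u$ solve \eqref{eq:lame} with the parameters $\lambda_1,\mu_1$. By (1) its strain vanishes in $D$, and the two media agree elsewhere. Therefore
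\[
\bC_{\lambda_1,\mu_1}e(u)=\bC_{\lambda_2,\mu_2}e(u)\quad\text{in }\Omega .
\]
So $u$ also solves \eqref{eq:lame} with the parameters $\lambda_2,\mu_2$, and has the same traction. This holds for all boundary data, and thus $\Lambda_{\lambda_1,\mu_1}=\Lambda_{\lambda_2,\mu_2}$. \qed

\end{document}
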